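\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\CAT}{\mathrm{CAT}}

\title{Prescribed Dehn functions for subgroups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose a non-decreasing function $g$ satisfies $g(\lambda n)\ge 2g(n)$ for some $\lambda$ and is computable in space proportional to the length of its output. We construct a finitely presented subgroup of a hyperbolic group whose Dehn function grows like $2^{g(n)}$. The examples include $\exp^k(n^\beta)$ for all integers $k\ge1$ and all algebraic $\beta>0$.
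\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Our results}

Hyperbolic groups are the groups with linear Dehn function, but their finitely presented subgroups need not be hyperbolic. Brady gave the first example and raised the problem of finding the Dehn functions of such subgroups \cite{Brady}. Dani and Riley return to this problem in \cite{DR}. They build free subgroups of hyperbolic groups with distortion $\exp^k(n^{p/q})$, where $\exp^k$ is the $k$-fold iterate of $\exp$. They note that the resulting doubles have those Dehn functions, and suggest seeking a range of Dehn functions among subgroups of $\CAT(0)$ or hyperbolic groups. The doubles contain $\Z^2$, so the hyperbolic case needs different groups. We construct such groups, for a much larger class of functions.

Call a function $g\colon\{1,2,\dots\}\to\{2,3,\dots\}$ \emph{admissible} if
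\begin{itemize}
\item $g$ is non-decreasing, and there is an integer $\lambda$ with $g(\lambda n)\ge 2g(n)$ for all $n$;
\item a Turing machine computes $g(n)$ from $n$, both in binary, in space $O(\log g(n))$.
\end{itemize}

\begin{mainthm}\label{main}
For every admissible $g$, there is a hyperbolic right-angled Coxeter group with a torsion-free finitely presented subgroup $K$ whose Dehn function is $\delta_K(n)\simeq 2^{g(n)}$.
\end{mainthm}

\begin{maincor}\label{examples}
Each of the following is $\simeq$-equivalent to the Dehn function of a finitely presented subgroup of a hyperbolic group.
\begin{enumerate}
\item $\exp^k(n^\beta)$, where $k\ge1$ and $\beta>0$ is a real number that can be approximated to within $1/m$ in space $O(m)$. For example, $\beta$ can be algebraic, $\pi$ or $e$.
\item The Ackermann function $A_k$, for each $k\ge2$. Here $A_1(n)=2n$ and $A_{k+1}(n)$ is the $n$-th iterate of $A_k$ applied to $1$.
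\end{enumerate}
\end{maincor}

\subsubsection*{Background}
Further non-hyperbolic finitely presented subgroups of hyperbolic groups were found by Lodha \cite{Lodha}, Kropholler \cite{Kropholler}, and Italiano, Martelli and Migliorini \cite{IMM}, among others. These are kernels of maps to free abelian groups. Gersten and Short \cite{GS} proved that finitely presented kernels of maps to $\Z$ have polynomially bounded Dehn functions, and Llosa Isenrich \cite{LI} extended this to all abelian quotients. Kropholler, Llosa Isenrich and Soroko \cite{KLS} obtained the explicit bound $n^{96}$ for Brady's example. We know of no published example in which a super-polynomial Dehn function of a subgroup of a hyperbolic group is determined.

More is known in other settings. Brady and Bridson \cite{BrBr} and Sapir, Birget and Rips \cite{SBR} realized wide classes of functions among all finitely presented groups. Among subgroups of $\CAT(0)$ groups, Bridson \cite{Bridson} realized the exponential function and Brady and Forester \cite{BF} a dense set of powers. Dani and Riley \cite{DR2} have used \cite{SBR} to realize a wide class of \emph{distortion} functions in hyperbolic groups, by subgroups that are not finitely presented.

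\subsubsection*{Innovations}
Our subgroups act on convex subsets of right-angled hyperbolic buildings, and we study them by pushing discs along height functions, as in \cite{BB,GS}. The heights come from data attached to pairs of non-commuting generators. This device is adapted from the thickenings of Lafont, Minemyer, Sorcar, Stover and Wells \cite{LMSSW}, which build on \cite{JNW}; see also \cite{IMN}. Having an extra relator at each height is reminiscent of Leary's branched covers \cite{Leary}. Treating integers as stacks of digits goes back at least to the modular machines of Aanderaa and Cohen \cite{AC}.

There are two new steps. The first is to glue complexes along walls so that each extra relator is a consequence of the next one along a computation. The second is a divergence estimate with the exact exponent. Without it, we would only trap $\delta_K(n)$ between $2^{g(n^{\varepsilon})}$ and $2^{g(n^{1/\varepsilon})}$ for some $\varepsilon>0$.

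\subsubsection*{Next steps}
Admissible functions grow at least like a power of $n$, so Theorem~\ref{main} says nothing about Dehn functions that are smaller than every $2^{n^\varepsilon}$. Our ambient group depends on $g$, and we do not know whether one hyperbolic group can serve for all $g$.

\subsubsection*{The organization of this article}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:motivation} outlines the construction. Section~\ref{sec:groups} defines $K$ and embeds it in a hyperbolic group. Section~\ref{sec:lower} proves the lower bound on $\delta_K$. Section~\ref{sec:div} contains the divergence estimate. Section~\ref{sec:upper} uses it to prove finite presentability and the upper bound. Section~\ref{sec:examples} deduces Corollary~\ref{examples}.

\subsection{Preliminaries}\label{sec:prelim}

Write $f\preceq f'$ if $f(n)\le Cf'(Cn+C)+Cn+C$ for some $C$, and $f\simeq f'$ if $f\preceq f'\preceq f$. Write $f\asymp f'$ if $f/f'$ is bounded above and away from zero. The letter $C$ denotes a positive constant that may change from line to line. For $v\in\Z^k$, let $|v|=\max_j|v_j|$. If $g$ is admissible, then $g(n)\ge n^\varepsilon/C$ for some $\varepsilon>0$, and $2^{a\,g(bn)}\simeq2^{g(n)}$ for all reals $a>0$ and integers $b\ge1$.

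The \emph{chord} of a path is the geodesic joining its endpoints. There is an absolute constant $D$, which we take to be a positive integer, with the following standard properties. Let $Y$ and $Y'$ be closed convex sets in a complete $\CAT(-1)$ space, and let $\pi$ be the nearest-point projection to $Y$.
\begin{itemize}
\item[(P1)] The set $\pi[y,y']$ lies within $D$ of $[\pi y,\pi y']$. If $d(\pi y,\pi y')\ge1$, then $[y,y']$ passes within $D$ of $\pi y$.
\item[(P2)] If $d(Y,Y')\ge D$, then $\pi(Y')$ has diameter at most $1/10$.
\item[(P3)] Suppose a geodesic starts at distance at least $D$ from $Y$, and its distance from $Y$ is non-decreasing. Then after time $\tau$ that distance has grown by at least $\tau-D$.
\end{itemize}

Let $\Pi\subset\Hy^3$ be a compact right-angled polyhedron with set of faces $S$. We regard $S$ as the generating set of the reflection group $W$. Pairwise adjacent faces have a common point, so there are at most three of them. Given non-trivial finite groups $G_s$ for $s\in S$, let $\Gamma$ be their graph product, in which $G_s$ and $G_t$ commute when $s$ and $t$ are adjacent. The \emph{building} $\B$ has one copy of $\Pi$, called a \emph{chamber}, for each element of $\Gamma$. The $s$-faces of the chambers in each coset of $G_s$ are identified. We use the following facts; see \cite[Chapter~18]{Davis} and \cite{GP}.

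The space $\B$ is $\CAT(-1)$ and $\Gamma$ acts on it properly and cocompactly, so $\Gamma$ is hyperbolic. The faces crossed by a minimal gallery from a chamber $c$ to a chamber $c'$ spell a reduced word. The element of $W$ it represents depends only on $(c,c')$, and is called the \emph{type} of that pair. Any two chambers lie in an \emph{apartment}, which is a convex copy of the tiled space $\Hy^3$. For each chamber $c$ of an apartment, there is a $1$-Lipschitz retraction onto the apartment that preserves the types of all pairs $(c,c')$. A component of the union of all $s$-faces is an \emph{$s$-wall}. It separates $\B$, and its union with any collection of its complementary components is convex.

\subsection{Motivation for our construction}\label{sec:motivation}

We will build a complex $X$ from copies of $\Pi$, and take $K=\pi_1X$. Each chamber of $X$ has a \emph{location} $v\in\Z^k$. Only finitely many chambers have locations of bounded size, and they supply the generators and relators of $K$. A face at location $v$ can be pushed into this finite part at the cost of area $2^{O(|v|)}$, unless it is one of the \emph{critical} faces.

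A critical face cannot be pushed directly. It can only be moved across a chamber to another critical face. We arrange that critical faces correspond to configurations of a machine, and that these moves correspond to its steps. Every computation ends at a small location, so $K$ is finitely presented. The cost of a critical face is exponential in the largest location that its computation visits.

It remains to know which critical faces a loop of length $n$ can enclose. The locations change fastest along certain hyperbolic planes. A circle of length $n$ in such a plane encloses a face at a location of size $R\log_\nu n+O(1)$, for constants $R$ and $\nu$. The divergence estimate shows that no loop does better. So we program the machine to recover $n$ from its input, up to a constant factor, and then to count to $g(n)$.

\section{Our groups}\label{sec:groups}

\subsection{The polyhedron}

Tile $\Hy^3$ by right-angled dodecahedra, and call the planes containing their faces \emph{mirrors}. Fix a mirror $P$ and one of its pentagons $\Delta$. Let $R\ge8$ be an integer. It is an absolute constant, whose value will be chosen in Proposition~\ref{prop:div}.

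\begin{lemma}\label{lem:poly}
There is a compact right-angled polyhedron $\Pi$, bounded by mirrors, with the following properties.
\begin{enumerate}
\item $\Pi\cap P=\Delta$. Five faces, which we call \emph{heavy}, meet $P$, and they are perpendicular to it. We call the other faces \emph{light}.
\item There are two faces $s_+$ and $s_-$, called the \emph{poles}, on opposite sides of $P$. Consider three sets of faces: the heavy faces, $s_+$ with its neighbours, and $s_-$ with its neighbours. Faces from different sets are disjoint.
\item $\Pi$ contains the normal collar of width $R$ on both sides of $\Delta$, and the normal collar of width $R$ on the inner side of each pole. These three collars are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
The five mirrors perpendicular to $P$ along the sides of $\Delta$ bound an infinite prism with two ends. In each end choose a mirror, far from $\Delta$, that cuts off a small cap in the interior of that end. In this mirror choose a compact convex union of pentagons $F_\pm$ that contains the unit disc about the projection of the centre of $\Delta$. The mirrors perpendicular to $F_\pm$ along its sides are also far from $\Delta$, and cut off small caps next to the first one.

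If the choices are far enough away, the collars of $\Delta$, $F_+$ and $F_-$ are disjoint and lie in the region bounded by all these mirrors. Let $\Pi$ be the intersection of all half-spaces that are bounded by mirrors and contain the three collars. It is compact, because every point at infinity is cut off by some mirror. It has the stated properties, with $s_\pm=F_\pm$.
\end{proof}

There are five pairs $\{s,t\}$ of non-adjacent heavy faces, which we call the \emph{heavy pairs}. Given a word on $S$ and a heavy pair $\{s,t\}$, delete all letters other than $s$ and $t$. The maximal blocks of equal letters that remain are the \emph{runs} for that pair. For $w\in W$, the \emph{run length} $\|w\|$ is the total number of runs in a reduced word for $w$. This does not depend on the reduced word, since $s$ and $t$ do not commute. Deleting letters cannot create runs. So
\[
\|ww'\|\le\|w\|+\|w'\|,\qquad\text{and}\qquad \|ww'\|\ge\|w\|+\|w'\|-5\ \text{ if the product is reduced.}
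\]

The heavy faces generate the group $W_0$ of reflections of $P$ in the sides of $\Delta$. Let $V(n)$ be the number of $w\in W_0$ with $\|w\|\le n$. For $y\in w\Delta$ and $y'\in w'\Delta$, write $\|y,y'\|=\|w^{-1}w'\|$; the ambiguity in this is bounded. The next lemma is a case of Coornaert's counting and shadow estimates \cite{Coornaert}. We include a proof. Its constants do not depend on $R$.

\begin{lemma}\label{lem:growth}
There are $\nu>1$ and $c_0>0$ with the following properties.
\begin{enumerate}
\item $V(n)\asymp\nu^n$.
\item Suppose a path in $P$ has $y$ on its chord and is covered by finitely many balls $B(y_i,2)$. Then $\sum_i\nu^{-\|y,y_i\|}\ge c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $W_0$, run length lies between word length and twice word length. Cutting reduced words in two gives $V(m+n)\le CV(m)V(n)$. So $\nu=\lim V(n)^{1/n}$ exists, and $V(n)\ge\nu^n/C$. We have $\nu>1$ because $W_0$ has exponential growth.

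A product $ww'$ is reduced unless some letter can both end $w$ and begin $w'$. The letters that can end, or begin, a given element are at most two adjacent sides of $\Delta$. By rotational symmetry, for each $w$ at least a fifth of the $w'$ with $\|w'\|\le m$ make $ww'$ reduced. By hyperbolicity, an element has boundedly many prefixes of a given run length. Hence $V(m+n)\ge V(m)\,(V(n)-V(n-1))/C$. Iterating gives $V(n)-V(n-1)\le C\nu^n$, and (1) follows.

For (2), one term suffices if the path enters $B(y,1)$. Otherwise the path meets every ray from $y$ in some half-plane that has $y$ on its boundary. This contains a half-plane bounded by a line of the tiling at bounded distance from $y$. Reflection in that line exchanges the smaller half-plane with its complement. So for large $n$ it contains the centres $y'$ of at least $\nu^n/C$ pentagons with $\|y,y'\|\le n$. For all but finitely many centres, $[y,y']$ meets some $B(y_i,2)$. Run length is additive along geodesics up to a constant, so at most $C\nu^{n-\|y,y_i\|}$ of these segments meet a given ball. Divide by $\nu^n$ and let $n\to\infty$.
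\end{proof}

\subsection{The machine}

Fix an admissible $g$, and define
\[
G(x)=g\big(V(\lfloor x/R\rfloor)\big)\qquad(x\in\N).
\]
Then $G$ is non-decreasing and grows at least exponentially. One can compute $V(m)$ in space $O(m)$ by enumerating words. So $G(x)$ can be computed in space $O(\log G(x))$.

We regard an integer as a stack of base-$4$ digits with the least significant on top. The stack ends in infinitely many $0$s or infinitely many $3$s. A \emph{stack machine} has finitely many states $q$, and its \emph{configurations} are all the pairs $(q,u)$ with $u\in\Z^k$. Each state has one instruction, of one of two kinds. To \emph{pop} stack $j$, write $u_j=4u_j'+a$ with $0\le a\le3$, replace $u_j$ by $u_j'$, and go to a state that depends on $a$. To \emph{push} a digit $a$ on stack $j$, replace $u_j$ by $4u_j+a$ and go to a given state. So every configuration begins an infinite \emph{trajectory}. The \emph{size} of $(q,u)$ is $|u|$.

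\begin{lemma}\label{lem:machine}
There are a stack machine and a constant $C$ with the following properties.
\begin{enumerate}
\item Along every trajectory, $u$ eventually stays in $\{0,-1\}^k$.
\item Suppose $x\ge2$, $|u|\le4x+3$, and at most one coordinate of $u$ exceeds $x$ in absolute value. Then for every $q$, all configurations on the trajectory of $(q,u)$ have size at most $CG(x)$.
\item There is a state $q_*$, whose instruction is a pop, such that for all large $x$ there is $u\in[0,x]^k$ for which the trajectory of $(q_*,u)$ reaches size at least $G(x)/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The machine has three \emph{input stacks} and some pairs of \emph{work stacks}. Call the digits $0$ and $3$ \emph{blank}. Each work stack consists of a finite string of $1$s and $2$s on top of a \emph{deep part} that starts with a blank. In these strings, each pair of work stacks holds one track of a tape, to the left and to the right of a head. The machine inspects a digit by popping it and pushing it back, and it treats a blank as an end of the tape. If it finds that the tracks end at different places, it enters its \emph{final phase}, in which it pops all the stacks in turn forever. Otherwise it works in rounds. On a tape of length $\ell$, a round is as follows.
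\begin{itemize}
\item[(a)] Move the head to each end in turn. From each deep part so exposed, pop two digits and then push a $0$.
\item[(b)] For each input stack in turn, sweep across the tape, popping and recording $2\ell$ digits. Then sweep back, pushing them on again. This gives three residues modulo $4^{2\ell}$. Represent each by an integer of least absolute value, and let $x^*$ be the smallest of the three absolute values.
\item[(c)] Decide whether $G(x^*)>4^\ell$, by running the algorithm for $G$ in space $C_1\ell$. For a large enough constant $C_1$, running out of space implies that the inequality holds. A fixed number of tracks suffices for this.
\item[(d)] If the inequality holds, lengthen the tape by one cell and start a new round. If not, enter the final phase.
\end{itemize}
Each step initializes the tracks it uses. The computations on the tape are run with a clock, which is kept on further tracks and advanced after every move by a sweep from end to end. Overflow sends the machine to the final phase. The clock is long enough that this does not happen in a round which is run from its beginning. The purpose of the clock is that, from \emph{any} configuration, the machine reaches the end of the current round or the final phase.

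Start from a configuration as in (2). The tape has length $\ell_0=O(\log x)$. The first round may be incomplete and meaningless. However, it can alter only the input stack that is being read at the outset, and it adds $O(\ell_0+1)$ digits to any stack. So sizes are at most $x^C$ during that round, and the deep parts are at most $Cx$ in absolute value. Every later reading restores the stack it reads. Of the three input stacks, at most one starts out exceeding $x$ and at most one is altered. Therefore $x^*\le x$ in every complete round, and such a round lengthens the tape only if $4^\ell<G(x)$.

So there are finitely many rounds. In the $i$-th round, the deep parts are at most $C(4^{-i}x+1)$ in absolute value and the tape has length at most $\ell_0+i+C$. Hence all sizes are at most $x^C+CG(x)=O(G(x))$. The final phase does not increase size and ends in $\{0,-1\}^k$. This proves (2). It also proves (1), since every configuration satisfies the hypothesis of (2) for some $x$.

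For (3), let $q_*$ begin a round, and put $x$ on all three input stacks. Take the deep parts to be $0$. Take a tape of length $\ell$ with $4^\ell\le x$ and $4^{2\ell}>2x$, which is possible for large $x$. Then $x^*=x$ in every round, so the tape grows until $4^\ell\ge G(x)$. When the head is at an end of that tape, some work stack is at least $4^{\ell-1}$.
\end{proof}

We put the machine in a convenient form. By doubling the set of states, we can colour the states by the poles $s_\pm$ so that every step changes the colour and $q_*$ has colour $s_+$. Add states so that each instruction ``push $a$ on stack $j$ and go to $q$'' is one of a family of four, with one for each digit. Each added state enters the final phase after its push, or follows its family to $q$. In the second case it affects a trajectory only by one initial push on the stack concerned. We treat that push as part of the incomplete first round, and when stack $j$ is an input stack, it is the one being read. So we use the second case, and Lemma~\ref{lem:machine} still holds.

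The instructions now fall into finitely many \emph{rules}. A rule $p$ consists of an index $j$, a state $q$, and states $q_0,\dots,q_3$ of the opposite colour. It is either one pop, leading from $q$ to the $q_a$, or a family of four pushes, leading from the $q_a$ to $q$. The colour of the $q_a$ is the \emph{split pole} of $p$.

The \emph{machine graph} has the configurations as its vertices. For each rule $p$ and each $v\in\Z^k$ it has an edge $(p,v)$. This edge joins $(q,v)$ to $(q_a,u)$, where $v_j=4u_j+a$ and $u_i=v_i$ for $i\ne j$. With edges directed as the machine runs, each vertex has exactly one outgoing edge.

\subsection{The definition}

Each pair $\{s,t\}$ of distinct non-adjacent faces of $\Pi$ has a \emph{register}. It holds either the symbol $*$, or a pair $(s,e)$ or $(t,e)$ with $e\in\{-1,0,1\}^k$. A \emph{memory} $\omega$ assigns a value to every register. The \emph{$s$-registers} are those whose pair contains $s$. Adjacent faces have no register in common.

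A memory is \emph{$(s,e)$-extreme} if every $s$-register holds $(s,e)$. For a pole $s$, it is \emph{$s$-special} if every $s$-register holds $*$. It is \emph{critical} if it is special for both poles.

For a rule $p$ with index $j$ and a face $s$, define $\theta_{p,s}(\omega)\in\Z^k$ as follows. It depends only on the $s$-registers.
\begin{itemize}
\item Suppose $s$ is light. If $\omega$ is $(s,e)$-extreme, then $\theta_{p,s}(\omega)$ is $e$, except that its $j$-th coordinate is multiplied by $4$ when $s$ is adjacent to the split pole of $p$. If $\omega$ is not $(s,e)$-extreme for any $e$, then $\theta_{p,s}(\omega)=0$.
\item Suppose $s$ is heavy. It belongs to two heavy pairs. The register of each contributes $Re$ to $\theta_{p,s}(\omega)$ if it holds $(s,e)$, and contributes $0$ otherwise.
\end{itemize}

A \emph{chamber} is a triple $c=(p,\omega,v)$, consisting of a rule, a memory and a \emph{location} $v=v(c)\in\Z^k$. For a pole $s$, the \emph{$s$-configuration} of $c$ is the endpoint of the edge $(p,v)$ whose state has colour $s$. For any face $s$, we declare $(p,\omega,v)$ and $(p',\omega',v')$ to be \emph{$s$-adjacent} in two cases.
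\begin{itemize}
\item \emph{Normal adjacency.} Neither memory is $s$-special, $p=p'$, the memories agree outside the $s$-registers, and $v-\theta_{p,s}(\omega)=v'-\theta_{p,s}(\omega')$.
\item \emph{Special adjacency.} The memories are equal and $s$-special, and the two chambers have the same $s$-configuration.
\end{itemize}
This is an equivalence relation. Its classes are finite, and we call them normal and special \emph{$s$-panels}. Passing to an $s$-adjacent chamber is an \emph{$s$-move}. Take a copy of $\Pi$ for each chamber, and identify the $s$-faces of the chambers in each $s$-panel.

Let $p_*$ be the rule containing the pop at $q_*$, and let $\omega_*$ be the memory in which every register holds $*$. The chambers $(p_*,\omega_*,v)$ all lie in one component. To see this, take a neighbour $s$ of $s_+$, a neighbour $t$ of $s_-$, and a coordinate vector $e$. An $s$-move to the $(s,e)$-extreme memory adds $e$ to $v$. A $t$-move can then reset the register of $\{s,t\}$ to $*$, and another $s$-move can reset the rest. These last two moves do not change $v$.

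Let $X$ be that component. Our group is
\[
K=\pi_1X.
\]

\subsection{Consequences of the definition}

\begin{lemma}\label{lem:embed}
There are finite elementary abelian $2$-groups $G_s$ such that $K$ embeds in their graph product $\Gamma$, and the universal cover $\tX$ embeds equivariantly as a convex subcomplex of the building $\B$. In particular $K$ is a torsion-free subgroup of a hyperbolic right-angled Coxeter group.
\end{lemma}

\begin{proof}
Give each chamber an \emph{$s$-label}. In a normal $s$-panel, the label is the list of values of the $s$-registers. In a special $s$-panel, it is the rule $p$, together with the digit $a$ if $s$ is the split pole of $p$. The chambers of a panel have distinct labels, and there are finitely many labels in all.

Suppose $s$ and $t$ are adjacent faces. We claim that $s$-moves and $t$-moves commute, and that a $t$-move changes neither the $s$-label nor the set of labels in the $s$-panel. For normal moves this holds because $s$ and $t$ have no register in common. Suppose instead that the $s$-panel is special. Then $t$ is a light face that is not a pole and is adjacent to no pole but $s$. The factor $4$ in $\theta_{p,t}$ ensures that a given change of the $t$-registers preserves the digit $a$. It also ensures that this change translates the $s$-configuration by the same vector for every chamber of the panel. This proves the claim. It follows that the chambers containing a given edge or vertex of $X$ form a product of panels.

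Identify the $s$-labels with distinct elements of a large elementary abelian $2$-group $G_s$. Associate $\iota^{-1}\iota'\in G_s$ to an $s$-move that changes the label from $\iota$ to $\iota'$. By the claim, this defines a homomorphism $K\to\Gamma$ and an equivariant map $\tX\to\B$. The link of a vertex of $\B$ is a join of three discrete sets, and the link of a vertex of $\tX$ maps isomorphically to a join of subsets of them. So the map is a local isometry. Therefore it is an isometric embedding \cite[II.4.14]{BH}. As $K$ acts freely on $\tX$, it injects into $\Gamma$ and is torsion-free.
\end{proof}

From now on we work in $\tX$, whose chambers inherit rules, memories and locations. The face shared by a special panel is called \emph{special}. A wall of $\tX$ that contains a special face consists of special faces, and we call it a special wall. The special walls cut $\tX$ into convex pieces, which we call \emph{sheets}. Minimal galleries in a sheet use only normal moves.

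A chamber with critical memory is called \emph{critical}, and so are its two special faces. A critical face lies only in critical chambers. Thus the critical faces and chambers map to the vertices and edges of the machine graph, respecting incidence.

Let $Z_M$ be the union of the chambers of $\tX$ with $|v|\le M$. The group $K$ acts cocompactly on each $Z_M$.

For chambers $c,c'$ of $\B$ whose type $w$ has $l$ light letters, define
\[
\rho(c,c')=\|w\|+8l/R.
\]
This satisfies the triangle inequality. Each normal $s$-panel contains exactly one $(s,e)$-extreme chamber for each $e$. We call the move to it the \emph{$(s,e)$-move}.

\begin{lemma}\label{lem:location}
\begin{enumerate}
\item If $c$ and $c'$ lie in the same sheet, then $|v(c)-v(c')|\le R\rho(c,c')+5R$.
\item Let $e$ be plus or minus a coordinate vector. A sequence of $n$ non-trivial moves, each an $(s,e)$-move for some $s$, changes the location by $be+O(1)$, where $b\ge n/C$.
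\end{enumerate}
\end{lemma}

\begin{proof}
A light move changes the location by at most $8$. The change due to heavy moves is a sum over the heavy pairs. For one pair, the changes telescope within each run. What remains is one term for the value of the register before the first run, one for its value between each two consecutive runs, and one for its value after the last. Each term is $0$ or $\pm Re'$, where $e'$ is the vector that the register holds. This proves (1).

After an $(s,e)$-move, the chamber remains $(s,e)$-extreme until there is a move across a face not adjacent to $s$. So the moves in (2) spell a reduced word. A light move adds $e$ or $4e$, unless the memory was already extreme for its face. That can only be inherited from the first chamber, so it happens at most three times. Each run adds $Re$, apart from an error in the first run of each heavy pair. Finally, two occurrences of a heavy letter in a reduced word are separated by a letter that does not commute with it. So the number of light letters plus the number of runs is at least $n/C$.
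\end{proof}

\section{The lower bound}\label{sec:lower}

We will show in Section~\ref{sec:upper} that $K$ is finitely presented. Granting this, we prove:

\begin{prop}\label{prop:lower}
$\delta_K(n)\succeq2^{g(n)}$.
\end{prop}

Let $x$ be large, take $u\in[0,x]^k$ from Lemma~\ref{lem:machine}(3), and let $c_1$ be a lift of the chamber $(p_*,\omega_*,u)$. Its $s_+$-face is critical, with configuration $(q_*,u)$. We first surround this face by a surface whose boundary is short and has bounded location.

\begin{lemma}\label{lem:plane}
There are chambers $c_w$ for $w\in W_0$, with $c_w$ and $c_{ws}$ distinct and $s$-adjacent for each heavy $s$, such that
\[
v(c_w)_j=\max\{u_j-R\|w\|,\,0\}+O(1)\qquad\text{for all }j.
\]
Only $c_1$ is critical.
\end{lemma}

\begin{proof}
The \emph{depth} of a line $\ell$ of the pentagonal tiling of $P$ is the least $\|w\|$ such that $w\Delta$ has a side on $\ell$. Define $e(\ell)_j=-1$ if the depth of $\ell$ is at most $u_j/R$, and $e(\ell)_j=0$ otherwise. When $ws$ is longer than $w$, obtain $c_{ws}$ from $c_w$ by the $(s,e(\ell))$-move, where $\ell$ separates $w\Delta$ from $ws\Delta$. This is well defined because moves across adjacent faces commute. These moves are non-trivial, and they write values other than $*$ in registers shared with the poles. So no $c_w$ with $w\ne1$ is critical.

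Follow a geodesic from $\Delta$ to $w\Delta$. Each run adds $Re(\ell)$ to the location, where $\ell$ is the line crossed by the last letter of the run. All lines crossed before the run length exceeds $u_j/R$ have $e(\ell)_j=-1$. Let $y$ be the point at which it does so, if there is one. Suppose a line of depth at most $u_j/R$ is crossed after $y$. By thinness of triangles and the almost additivity of run length, that line passes within a bounded distance of $y$. There are boundedly many such lines, and the formula follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We use cellular chains with coefficients in $\Z/2$. Put $m=\lceil x/R\rceil$. Let $\xi$ be the sum, over $w\in W_0$ with $\|w\|\le m$, of the light faces of $c_w$ on the $s_+$ side of $\Delta$. It has $O(\nu^m)$ faces, and its only critical face is the $s_+$-face of $c_1$.

The boundary edges contributed by $c_w$ lie in heavy faces. Those in the $s$-face cancel with edges contributed by $c_{ws}$, unless $\|ws\|>m$. So by Lemma~\ref{lem:plane}, $\partial\xi$ lies in $Z_M$ for some $M$ independent of $x$. It has at most $L$ edges, where $L\asymp\nu^m$.

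Decompose $\partial\xi$ into loops. Since $K$ is finitely presented and acts cocompactly on each $Z_M$, there is $M'$, independent of $x$, such that we can fill these loops in $Z_{M'}$ with total area at most
\begin{equation}\label{eq:area}
CL\big(\delta_K(CL)+L\big).
\end{equation}
Let $\eta$ be the resulting $2$-chain. As $\tX$ is contractible, the cycle $\xi+\eta$ is the boundary of a finite set of chambers $\mathcal C$.

We claim that $\mathcal C$ contains a chamber $c$ with $|v(c)|\ge G(x)/C$. Choose a configuration of size at least $G(x)/C$ on the trajectory of $(q_*,u)$. Let $\mathcal S$ be the set of configurations whose trajectories pass through it. By Lemma~\ref{lem:machine}(1) it lies on no cycle, so its outgoing edge is the only edge of the machine graph with exactly one endpoint in $\mathcal S$. The trajectories from the critical faces of $Z_{M'}$ have bounded size, so for large $x$ none of those faces maps into $\mathcal S$. Thus an odd number of critical faces of $\xi+\eta$ map into $\mathcal S$. So an odd number of critical chambers of $\mathcal C$ map to that outgoing edge. This proves the claim.

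Choose a heavy face, a neighbour of $s_+$ and a neighbour of $s_-$. They are pairwise non-adjacent, so the reduced words $w$ in these three letters form a trivalent tree. Let $N_w\in\Z/2$ count the chambers $c'\in\mathcal C$ such that $(c,c')$ has type $w$. Then $N_1=1$, and $N_w=0$ for all long $w$. So every infinite branch of the tree has an edge from some $w$ to $ws$ with $N_w\ne N_{ws}$. The chambers of types $w$ and $ws$ are partitioned into $s$-panels. One of these panels must contain an odd number of chambers of $\mathcal C$, and so its face lies in $\xi+\eta$.

This panel is normal, and it is reached from $c$ by normal moves, each of which changes the location by a bounded amount. Every face of $\xi+\eta$ lies in a chamber with $|v|\le x+C$. Since $G$ grows exponentially, the word $w$ therefore has length at least $G(x)/C$. At that depth the tree has at least $2^{G(x)/C}$ disjoint branches, and they yield distinct faces. So $\xi+\eta$ has at least $2^{G(x)/C}$ faces.

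Put $n=V(\lfloor x/R\rfloor)$, so that $G(x)=g(n)$ and $L\asymp n$. Comparing with \eqref{eq:area} gives $\delta_K(Cn)\ge2^{g(n)/C}$ for all large $x$. Consecutive values of $n$ have bounded ratios, so the proposition follows.
\end{proof}

\section{Paths and their chords}\label{sec:div}

In this section we bound the locations that a geodesic between two points of a short loop can visit. The difficulty is that crossing a special wall rescales the location. So we must allow paths to wander beyond walls at no cost.

\subsection{A sharp divergence estimate}

Assign to each point of $\B$ a chamber containing it, and so regard $\rho$ as a pseudometric on $\B$. Other choices change $\rho$ by at most an absolute constant. A \emph{heavy plane} is a component of the union of the copies of $\Delta$ in $\B$. It is convex, since any two of its points lie in a copy of $P$ in some apartment. By Lemma~\ref{lem:poly}(3), the heavy planes, the $s_+$-walls and the $s_-$-walls are pairwise at least $2R$ apart. Let $r(y)$ be the distance from $y$ to the nearest heavy plane.

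\begin{lemma}\label{lem:light}
There is a constant $A$, independent of $R$ and of the groups $G_s$, such that whenever $d(y,y')\le R$,
\[
\rho(y,y')\le A+A\int_{[y,y']}e^{-r}.
\]
\end{lemma}

\begin{proof}
Work in an apartment. The letters of the type correspond to mirrors that meet $[y,y']$. There are $O(R)$ of these, so the light letters contribute $O(1)$ to $\rho$.

For a heavy pair $\{s,t\}$, fix a Lipschitz function on $\Delta$ that is $0$ on the side in $s$ and $1$ on the side in $t$. Compose it with the projection $\Pi\to\Delta$, and use the same function in every chamber. Its gradient is $O(e^{-r})$, because projection to a plane contracts by that factor. Each change of run corresponds to a subsegment along which this function changes by $1$, and these subsegments do not overlap.
\end{proof}

An \emph{obstacle} is the union of an $s_\pm$-wall with some of its complementary components. Fix a family of disjoint obstacles. They are convex and pairwise at least $2R$ apart. For a rectifiable path $\gamma$, let $\gamma^\circ$ be the part of $\gamma$ outside the obstacles, and let $\ell(\gamma)$ be the length of that part. Call a pair $(\gamma,z)$ \emph{good} if $\ell(\gamma)\ge1/2$, the point $z$ lies on the chord of $\gamma$, and $z$ is at least $D$ from every obstacle.

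\begin{prop}\label{prop:div}
If $R$ exceeds an absolute constant, then there is $\kappa>0$ such that every good pair satisfies
\[
\ell(\gamma)\ge\kappa\,\nu^{\rho(z,\gamma^\circ)}.
\]
\end{prop}

\begin{proof}
Put $\Lambda(\gamma,z)=\ell(\gamma)\,\nu^{-\rho(z,\gamma^\circ)}$. If $\gamma_i$ are non-overlapping subpaths of $\gamma$ and $z_i$ are any points, the triangle inequality for $\rho$ gives
\begin{equation}\label{eq:subdiv}
\Lambda(\gamma,z)\ge\sum_i\nu^{-\rho(z,z_i)}\Lambda(\gamma_i,z_i).
\end{equation}
If $(\gamma,z)$ is good and $\gamma^\circ$ meets $B(z,R)$, then $\Lambda(\gamma,z)\ge\kappa_0:=\frac12\nu^{-A(R+1)}$. We will prove $\Lambda\ge\kappa$, for a suitable $\kappa\le\kappa_0$, by induction on $\lceil2\ell(\gamma)\rceil$.

We use the following observation twice. Suppose a convex set $Y$ is at least $D$ from every obstacle, and the endpoints of a path project to points of $Y$ at distance $1$. Then the path has $\ell\ge1/2$. Otherwise it would meet at most one obstacle, whose projection has diameter at most $1/10$ by (P2).

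\medskip\noindent\emph{Step 1: moving along the chord.}
Let $(\gamma,z)$ be good, and let $T$ be an integer with $2D+2\le T\le R/2$. Suppose $\int e^{-r}\le B$ along every segment of the chord of length at most $T$ that starts at $z$. We claim that, given the induction hypothesis for paths whose $\ell$ is at most $\ell(\gamma)-1/2$,
\begin{equation}\label{eq:step1}
\Lambda(\gamma,z)\ge\min\big\{\kappa_0,\ (T-2D)\,\nu^{-A(B+D+2)}\kappa\big\}.
\end{equation}

We may assume that $\gamma^\circ$ misses $B(z,R)$. At most one obstacle meets the open ball $B(z,R)$. The distance to it is convex, so it is non-decreasing along the chord in one of the two directions from $z$. The endpoint of $\gamma$ in that direction lies in $\gamma^\circ$ or in another obstacle, so it is at least $R$ from $z$. Let $y_i$ be the point at distance $i$ from $z$ in that direction. The segment $Y=[y_0,y_T]$ is at least $D$ from every obstacle, and the endpoints of $\gamma$ project to the endpoints of $Y$.

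So $\gamma$ has non-overlapping subpaths $\gamma_i$, for $2D\le i<T$, whose endpoints project to $y_i$ and $y_{i+1}$. Each has $\ell(\gamma_i)\ge1/2$. By (P1), its chord contains a point $z_i$ within $D$ of $y_i$. By (P3), and since $R$ is large, $z_i$ is at least $D$ from every obstacle. Thus $(\gamma_i,z_i)$ is good. There are at least two of these subpaths, so the induction hypothesis applies to each. Lemma~\ref{lem:light} gives $\rho(z,z_i)\le A(B+D+2)$, and \eqref{eq:subdiv} gives \eqref{eq:step1}.

\medskip\noindent\emph{Step 2: far from the heavy planes.}
Fix an integer $T\ge2D+2$ with $(T-2D)\nu^{-A(D+3)}\ge1$. It does not depend on $R$. If $r(z)\ge2T$, then Step~1 applies with $B=1$, because $Te^{-T}\le1$. So $\Lambda(\gamma,z)\ge\kappa$.

\medskip\noindent\emph{Step 3: near a heavy plane.}
Suppose $z$ is within $2T$ of a heavy plane $\mathcal P$. Take $R>4T$. Then $\mathcal P$ is at least $2R$ from every obstacle. Let $\pi$ be the projection to $\mathcal P$.

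First consider a good pair $(\gamma',z')$ such that $z'$ is within $2T$ of $\mathcal P$ and the endpoints of $\gamma'$ have projections at most $2$ apart. By (P1), the projection of its chord has diameter at most $2D+2$. So a point of the chord at distance $\tau$ from $z'$ is at least $\tau-2T-2D-2$ from $\mathcal P$. For $\tau\le R/2$, no other heavy plane is closer. Hence Step~1 applies, with $\lfloor R/2\rfloor$ in place of $T$ and with a bound $B$ that does not depend on $R$. We get
\begin{equation}\label{eq:step3}
\Lambda(\gamma',z')\ge\min\{\kappa_0,\ c_1R\,\kappa\}
\end{equation}
for an absolute constant $c_1>0$.

If the endpoints of $\gamma$ have projections at most $2$ apart, then \eqref{eq:step3} applies to $(\gamma,z)$. Otherwise, cut $\gamma$ greedily into subpaths $\gamma_i$ such that $\pi\gamma_i$ starts at a point $y_i$, stays within $1$ of $y_i$, and ends at distance exactly $1$ from it. Discard any incomplete last piece. The balls $B(y_i,2)$ cover $\pi\gamma$. By (P1), the chord of $\gamma_i$ contains a point $z_i$ within $D$ of $y_i$. Then $(\gamma_i,z_i)$ is good and satisfies \eqref{eq:step3}.

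By (P1) again, the chord of $\pi\gamma$ contains a point $y$ within $2T+D$ of $z$. Retract $\B$ onto an apartment containing that chord, based at a chamber containing $y$. This fixes the chord, takes $\mathcal P$ into a copy of $P$, and preserves types as seen from that chamber. So Lemma~\ref{lem:growth}(2) gives $\sum_i\nu^{-\rho(z,z_i)}\ge c_2$, for an absolute constant $c_2\in(0,1]$.

In either case, \eqref{eq:subdiv} and \eqref{eq:step3} give $\Lambda(\gamma,z)\ge c_2\min\{\kappa_0,c_1R\kappa\}$. Choose $R$ with $c_1c_2R\ge1$, and take $\kappa=c_2\kappa_0$. This completes the induction.
\end{proof}

This fixes $R$. The choice did not depend on the groups $G_s$, and so did not depend on the machine.

\subsection{Locations along chords}

\begin{cor}\label{cor:chord}
For each $M$ there is $C$ with the following property. Suppose a chamber $c$ of $\tX$ meets the chord of a path $\gamma$ in $Z_M$ of length at most $n$, where $n\ge2$. Put $x=\lceil R\log_\nu n+C\rceil$. Then $|v(c)|\le4x+3$, and at most one coordinate of $v(c)$ exceeds $x$ in absolute value.
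\end{cor}

\begin{proof}
Let $z$ be a point of $c$ on the chord. If $z$ is within $D$ of a special wall $\mathcal W$, let $U$ be the union of the sheets adjacent to $\mathcal W$. In this case $c$ has a face in $\mathcal W$, by Lemma~\ref{lem:poly}(3). Otherwise, let $U$ be the sheet containing $z$. For each special wall other than $\mathcal W$ that meets $U$, form an obstacle from the corresponding wall of $\B$ and all its complementary components that do not contain $z$. These obstacles are disjoint and at least $D$ from $z$.

If $\ell(\gamma)\ge1/2$, then Proposition~\ref{prop:div} gives a point $y\in\gamma^\circ$ with $\rho(z,y)\le\log_\nu n+C$. If $\ell(\gamma)<1/2$, then $\gamma$ meets no obstacle, since otherwise $\gamma$ and its chord would lie within $1/2$ of that obstacle. So $z$ is within $1/2$ of $\gamma^\circ$, and again there is such a point $y$.

The point $y$ lies in a chamber $c'$ of $U$ with $|v(c')|\le M$. If $c$ and $c'$ lie in the same sheet, Lemma~\ref{lem:location}(1) gives $|v(c)|\le R\log_\nu n+C$. If they do not, the same bound holds for the chamber $c''$ that lies in the sheet of $c'$ and shares the face of $c$ in $\mathcal W$. The chambers $c$ and $c''$ lie over edges of the machine graph with a common endpoint. So $v(c)$ is obtained from $v(c'')$ by popping at most one stack and pushing on at most one stack.
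\end{proof}

\section{The upper bound}\label{sec:upper}

\subsection{Pushing the non-critical faces}

\begin{prop}\label{prop:push}
For each $M$ there are constants $M'$ and $C$ and a map $\Phi$ from the $1$-skeleton of $\tX$ to that of $Z_{M'}$ with the following properties. It takes edges to edge paths and is the identity on the $1$-skeleton of $Z_M$. For every non-critical face $\sigma$ of a chamber $c$, the loop $\Phi(\partial\sigma)$ has area at most $2^{C(|v(c)|+1)}$ in $Z_{M'}$.
\end{prop}

\begin{proof}
We construct $\Phi$ as a composition of $2k$ maps $\Phi_e$, one for each signed coordinate vector $e$. Suppose $e$ is minus the $j$-th coordinate vector; the other sign is symmetric.

Call a face $s$ of a chamber $c$ \emph{free} if it is not special and $c$ is not $(s,e)$-extreme. The \emph{descendants} of $c$ are $c$ and the chambers obtained from it by sequences of $(s,e)$-moves across free faces. Non-adjacent faces share a register. So the non-free faces of $c$ are pairwise adjacent, unless $c$ is critical, in which case they are the two poles.

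Fix $M_1$ much larger than $M$. Call a chamber \emph{high} if some descendant has $v_j>M_1$. Call a special panel high if all its chambers are high. Descendants of a chamber that is not high are not high. By Lemma~\ref{lem:location}(2), a high chamber has $v_j>M_1-C$, and a descending sequence of high chambers starting at $c$ has length at most $C(|v(c)|+1)$.

Let $\sigma$ be a vertex, edge or face of $c$. If $\sigma$ lies in a free face $s$, then it is also a cell of the chamber reached by the $(s,e)$-move. After at most three such moves, we reach a chamber in which $\sigma$ lies in no free face. The chambers containing $\sigma$ form a product of panels. So this chamber is determined by $\sigma$ if $\sigma$ is not in a special wall, and its special panel is determined by $\sigma$ otherwise. Call that chamber or panel the \emph{owner} of $\sigma$. If the owner of a cell is not high, then the same is true of the cells in its boundary.

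For each high special panel, with face $F$, let $U_F$ be the union of the sides of $F$ that lie in free faces. This is the same for all chambers of the panel, and it is an arc or all of $\partial F$. Choose a retraction $\phi_F\colon\partial F\to U_F$ that takes edges to edge paths of bounded length.

For each high non-critical chamber $c$, let $U_c$ be the union of its free faces, together with its special face if it has one whose panel is not high. The faces omitted are pairwise adjacent, so $U_c$ is a disc or a sphere. Choose a retraction $\phi_c$ from the $1$-skeleton of $c$ to that of $U_c$ that takes edges to edge paths of bounded length. If $c$ has a special face $F$ whose panel is high, then $U_F\subset U_c$, and we require $\phi_c$ to agree with $\phi_F$. Critical chambers own no cells, so they need no such map.

Define $\Phi_e$ to be the identity on vertices and edges whose owners are not high. On the others, define it recursively as $\Phi_e\circ\phi$, where $\phi$ is the retraction belonging to the owner. Each cell of $U_F$ or $U_c$ either has an owner that is not high, or has an owner that is reached by descending. So the recursion terminates. It gives $\Phi_e=\Phi_e\circ\phi_c$ on the whole $1$-skeleton of each high non-critical chamber $c$.

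Let $\sigma$ be a non-critical face of $c$. After descending at most once, we may assume that $\sigma$ is not free, and then $c$ is not critical. If the owner of $\sigma$ is not high, then $\Phi_e$ fixes $\partial\sigma$. Otherwise $c$ is high, and $\phi_c(\partial\sigma)$ is a loop of bounded length in the simply connected complex $U_c$. It bounds a diagram there with boundedly many faces. Each of these is non-critical, and either is free or has an owner that is not high. By induction, $\Phi_e(\partial\sigma)$ bounds a diagram with at most $2^{C(|v(c)|+1)}$ faces, all of them non-critical.

Each face of this diagram, and each cell in the image under $\Phi_e$ of an edge of $c$, belongs to a descendant $c'$ of $c$ that either is not high or is specially adjacent to a chamber that is not high. Moreover $c'$ is boundedly many steps below $c$ or below a high chamber. So by Lemma~\ref{lem:location}(2),
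\[
\min\{v(c)_j,0\}-C\le v(c')_j\le4M_1+C,\qquad |v(c')_i-v(c)_i|\le C\ \text{ for }i\ne j.
\]
Thus the composition $\Phi$ of all $2k$ maps lands in some $Z_{M'}$ and satisfies the area bound. It is the identity on $Z_M$, because no chamber with $|v|\le M$ is high for any $e$.
\end{proof}

\subsection{Filling loops}

Take $M\ge4$, and take $M'$ and $\Phi$ from Proposition~\ref{prop:push}.

\begin{lemma}\label{lem:critical}
Suppose the configuration of a critical face $F$ satisfies the hypothesis of Lemma~\ref{lem:machine}(2) for $x$. Then $\Phi(\partial F)$ has area at most $2^{CG(x)}$ in $Z_{M'}$.
\end{lemma}

\begin{proof}
Lift the trajectory of the configuration. This gives critical faces $F=F_0,F_1,\dots,F_N$, such that $F_i$ and $F_{i+1}$ are the poles of a critical chamber. We stop at the first $F_N$ whose configuration has size at most $1$. No configuration is repeated before then, and all have size at most $CG(x)$. So $N$ is at most polynomial in $G(x)$.

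The other faces of the chamber between $F_i$ and $F_{i+1}$ are non-critical, and they form an annulus from $\partial F_i$ to $\partial F_{i+1}$. By Proposition~\ref{prop:push}, the area of $\Phi(\partial F_i)$ exceeds that of $\Phi(\partial F_{i+1})$ by at most $2^{CG(x)}$. Finally $F_N$ lies in $Z_M$, so $\Phi(\partial F_N)=\partial F_N$ has area at most $1$.
\end{proof}

\begin{prop}\label{prop:fill}
Every loop of $n\ge2$ edges in $Z_M$ has area at most $2^{Cg(Cn)}$ in $Z_{M'}$, for some integer $C$.
\end{prop}

\begin{proof}
Cone off the loop by geodesics from one of its vertices. Since $\tX$ is $\CAT(-1)$, this gives an $O(n)$-Lipschitz map of a disc into $\tX$. Subdivide the disc into $O(n^2)$ small triangles and apply cellular approximation. The result is a van~Kampen diagram for the loop with $O(n^2)$ faces, each of which is a face of a chamber that meets the cone.

Each such chamber meets the chord of a subpath of the loop. So its location satisfies the conclusion of Corollary~\ref{cor:chord}, for some $x\le R\log_\nu n+C$. The configurations of its critical faces, if it has any, therefore satisfy the hypothesis of Lemma~\ref{lem:machine}(2).

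Apply $\Phi$ to the $1$-skeleton of the diagram. This fixes the loop. By Proposition~\ref{prop:push} and Lemma~\ref{lem:critical}, the image of the boundary of each face has area at most $2^{CG(x)}$ in $Z_{M'}$. By Lemma~\ref{lem:growth}(1),
\[
G(x)=g\big(V(\lfloor x/R\rfloor)\big)\le g(Cn).
\]
Summing over the faces completes the proof, since $g$ grows at least like a power.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{lem:embed}, $K$ is a torsion-free subgroup of a hyperbolic right-angled Coxeter group. Fix a vertex $o\in Z_4$. Applying $\Phi$ to paths between points of the orbit $Ko$ shows that this orbit lies in one component of some $Z_{M'}$. The action of $K$ on that component is free and cocompact, so $K$ is finitely generated.

Represent a finite generating set by edge paths starting at $o$, and choose $M\ge4$ so that $Z_M$ contains them. A word of length $n$ that represents the identity gives a loop of $O(n)$ edges in $Z_M$. By Proposition~\ref{prop:fill}, this bounds a diagram of area at most $2^{Cg(Cn)}$ in a fixed $Z_{M'}$. Replace each vertex of the diagram by a nearby point of $Ko$. As $K$ acts cocompactly on $Z_{M'}$, each face becomes a relation of bounded length. So $K$ is finitely presented and $\delta_K(n)\preceq2^{g(n)}$. Proposition~\ref{prop:lower} gives the reverse inequality.
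\end{proof}

\section{Explicit functions}\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{examples}]
For (1), let $\beta_m$ be a positive rational approximation to $\beta$ within $1/m$ that is computed in space $O(m)$. Define
\[
g(n)=\max\big\{2^{\lceil m\beta_m\rceil}\ :\ 1\le m\le1+\log_2n\big\}.
\]
This is non-decreasing, is computable in space $O(\log n)$, and satisfies $g(n)\asymp n^\beta$. So it is admissible. If $g$ is admissible, then so is $2^g$. Theorem~\ref{main} therefore realizes the result of applying $t\mapsto2^t$ to $g(n)$ any number $k\ge1$ of times. Rescaling $n$ absorbs the multiplicative constants and the change of base, so this function is $\simeq\exp^k(n^\beta)$.

For (2), $A_2(n)=2^n$ is covered by (1). For $k\ge3$, the function $A_k$ at least doubles when $n$ increases by $1$. Its recursive definition computes it while storing $O(k)$ numbers, none larger than the output. So it is admissible. Since $A_k(n)\le2^{A_k(n)}\le A_k(n+1)$, Theorem~\ref{main} realizes it.
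\end{proof}

\end{document}
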